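\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aff}{\mathrm{Aff}_{\Z}(\R^q)}
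\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Mreg}{\widetilde M^{\mathrm{reg}}}

\title[Leaf spaces of source proper Poisson manifolds]{The leaf spaces of Poisson manifolds of source proper type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the leaf spaces of Poisson manifolds of source proper type and of strong source proper type, without assuming regularity. Using holomorphic spheres in the leaves, we show that all singularities of such a Poisson manifold are governed by a single compact Lie algebra, and in the strong case by a single compact Lie group. Apart from a finiteness condition on periods in the strong case, this is the only restriction. As an application we determine all Weyl groups of Poisson manifolds of source proper type.
\end{abstract}

\maketitle

\section{Introduction}

Compact Lie groups are classified by finite combinatorial data, their root data. Poisson manifolds of compact types were introduced in \cite{CF,CFM1} as the counterpart of compact Lie algebras in Poisson geometry, and a good part of Lie theory has since been extended to them: they have Weyl groups, Weyl chambers and a Weyl integration formula \cite{CFM2,CFM3}. These structures are assembled from local pieces, one for each symplectic leaf, and they can be far more complicated than those of a Lie group. For example, the Weyl group can be an infinite Coxeter group. In this paper we determine exactly which of them occur when the source fibres of the integrating groupoid are compact.

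Let us fix the terminology. All our symplectic groupoids $\G\rightrightarrows M$ are Hausdorff, with connected base and connected source fibres. We call $\G$ \emph{source proper} if its source map $\s$ is proper. The induced Poisson structure on $M$ is then of \emph{source proper type}. It is of \emph{strong} source proper type if its Weinstein groupoid, the integration with simply connected source fibres, is Hausdorff and source proper. This class contains the duals of compact semisimple Lie algebras, and its compact members are the Poisson manifolds of strong compact type.

The basic invariant of such a Poisson manifold is its leaf space. In the regular case this is an integral affine orbifold \cite{CFM2}. Mart\'inez Torres \cite{Mar} used K3 surfaces to build a Poisson manifold of strong compact type over a circle. Zwaan \cite{Zw} extended this to all strongly integral affine circles and 2-tori, and raised the question of which leaf spaces occur. The singular case was taken up by Crainic, Fernandes and Mart\'inez Torres \cite{CFM3}. They showed that the leaf space is still an integral affine orbifold, defined its Weyl group, and proved that singular leaves occur only if $M$ is not compact. In an appendix to that paper, Mundinger showed that a Weyl group which is finite is of Lie type.

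To state our result we describe the leaf space $B$ more closely. Near a leaf with isotropy group $K$, it is a neighbourhood of the origin in the Weyl chamber of $K$, divided by a finite group. Globally $B=C/\Gamma$, where $C$ is a manifold with corners with a developing map $\delta:C\to\R^q$, and $\Gamma$ is a group of integral affine transformations of $\R^q$. Each facet of $C$ has a \emph{label} $(a,\alpha)$, consisting of a simple coroot and a simple root of an isotropy group. We view the coroot $a$ as an affine function on $\R^q$ vanishing on the facet, and the root $\alpha$ as a vector in $\Z^q$. We call a structure of this kind a \emph{Weyl orbifold} (Definition \ref{def:weyl}). Its definition imposes no relation between the labels of facets that do not meet.

\begin{mainthm}
Let $B=C/\Gamma$ be a Weyl orbifold.
\begin{enumerate}[\rm(a)]
\item $B$ is the leaf space of a source proper symplectic groupoid if and only if
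\begin{itemize}
\item[\rm(L)] only finitely many coroots $a_1,\dots,a_r$ occur in the labels, there is a Cartan matrix $(n_{ij})$ of finite type such that $da_i(\alpha)=n_{ij}$ for every label $(a_j,\alpha)$, and $\delta$ is a local homeomorphism from $C$ to $\{a_1\geq0,\dots,a_r\geq0\}$.
\end{itemize}
\item $B$ is the leaf space of the Weinstein groupoid of a Poisson manifold of strong source proper type if and only if {\rm(L)} holds and
\begin{itemize}
\item[\rm(G)] each coroot $a_j$ occurs in only one label;
\item[\rm(P)] the translational parts of the elements of $\Gamma$ generate a finitely generated subgroup of $\R^q$.
\end{itemize}
\end{enumerate}
\end{mainthm}

Together, (L) and (G) say that the labels are the simple coroots and roots of \emph{one} compact connected Lie group $G$, and that $B$ is locally modelled on the Weyl chamber of $G$. Condition (P) is automatic if $\Gamma$ is finitely generated. The question of \cite{Zw} concerns compact $B$ without facets, where the three conditions are empty. In the presence of singular leaves they are severe restrictions, as the following two consequences show.

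\begin{cor}\label{cor:levi}
Let $(M,\pi)$ be of source proper type. There is a compact Lie algebra $\g$ such that every isotropy Lie algebra of $\pi$ is isomorphic to the stabiliser of a point of $\g^*$. In the strong case there is a compact connected Lie group $G$ such that the identity component of every isotropy group of the Weinstein groupoid is isomorphic to a coadjoint stabiliser in $G$.
\end{cor}

For instance, $\mathfrak{su}(3)$ and $\g_2$ cannot both be isotropy Lie algebras of one Poisson manifold of source proper type.

\begin{cor}\label{cor:weyl}
A Coxeter system $(W,I)$ with $I$ countable is the Weyl group of a Poisson manifold of source proper type if and only if there are a finite crystallographic Coxeter system $(W_0,I_0)$ and a map $\kappa:I\to I_0$ such that
\[ m(s,t)=m_0(\kappa(s),\kappa(t))\quad\text{whenever } m(s,t)<\infty. \]
Here $m$ and $m_0$ are the Coxeter matrices. Every such system occurs for a Poisson manifold of strong source proper type.
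\end{cor}

Thus every finitely generated right-angled Coxeter system occurs, while the only irreducible affine system that occurs is the infinite dihedral one. By contrast, all affine Weyl groups occur for twisted Dirac structures, through the conjugacy classes of compact Lie groups \cite{CFM3}.

The proof runs as follows. As a regular leaf approaches a facet, a family of 2-spheres in it collapses. The coroot is the area of these spheres, and the root is read off from the Euler class of the resulting sphere bundle. We show that Gromov--Witten invariants recover both, so that labels can be compared across the whole leaf space. The volume polynomial of \cite{CFM3} then forces the Cartan matrix to be of finite type. For the converse in the strong case we replace the K3 surfaces of \cite{Mar,Zw} by symplectic Kummer manifolds and couple them to coadjoint orbits.

Some of these ideas have precedents elsewhere. Gromov--Witten invariants of extremal rational curves go back to Ruan \cite{Ru}. Reflections attached to $\CP^1$-fibrations were used by Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW} to characterise flag varieties. Our labels are close to the local root systems of Knop \cite{Kn}. We stress that we classify leaf spaces, with their effective orbifold structure. We do not treat the finer classification up to Morita equivalence, which also involves the gerbes of \cite{CFM2}.

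The paper has three further sections. Section \ref{sec:back} recalls the local model and constructs the Weyl orbifold of a source proper groupoid. Section \ref{sec:gw} proves that (L), (G) and (P) are necessary. Section \ref{sec:ex} contains the constructions and the proof of Corollary \ref{cor:weyl}.

\section{Background \& the leaf space of a source proper groupoid}\label{sec:back}

In this section and the next, $\G\rightrightarrows M$ is a source proper symplectic groupoid. The material in this section is a reformulation of parts of \cite{CFM2,CFM3}.

\subsection{The local model}

Let $(Q,\Omega)$ be a free Hamiltonian space of a compact group $K$. Assume that its moment map $J$ is proper as a map onto its image and has connected fibres. Then the \emph{gauge groupoid}
\[ (Q\times_J Q)/K\rightrightarrows Q/K \]
is a source proper symplectic groupoid integrating the quotient Poisson structure. Its source fibres are the fibres of $J$ (see \cite[Proposition 5.6]{CFM1}).

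Fix $x\in M$. The isotropy group $K=\G_x$ is compact, and $P=\s^{-1}(x)$ is a compact connected principal $K$-bundle over the leaf $(S,\omega_S)$ through $x$. Choose a connection $\theta$ on it. We omit pullbacks from the notation where they are clear.

\begin{thm}[{\cite[Section 8]{CFM1}, \cite[Section 2.2]{CFM3}}]
There are a saturated open neighbourhood $U$ of $S$ and an invariant ball $V\subset\fk^*$ such that $\G|_U$ is isomorphic to the gauge groupoid of the Hamiltonian $K$-space $(P\times V,\ \omega_S+d\langle\xi,\theta\rangle)$.
\end{thm}

Let $T$ be a maximal torus of the identity component $K^0$. Let $\ft_+^*\subset\ft^*\subset\fk^*$ be a closed Weyl chamber and put $V_+=V\cap\ft_+^*$. At a point $[p,\xi]\in U$ with $\xi\in V_+$, the source fibre is $P$, the isotropy group is $K_\xi$ and the leaf is $P/K_\xi$. The symplectic form of this leaf pulls back to a closed form $\omega_\xi$ on $P/T$, and further to $\omega_S+d\langle\xi,\theta\rangle$ on $P$. Therefore
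\begin{equation}\label{eq:locvar}
[\omega_\xi]=[\omega_S]+\langle\xi,c\rangle ,
\end{equation}
where $c$ is the Chern class of $P\to P/T$. We normalise $c$ to be the class of the curvature, so that its periods lie in the lattice $\ker(\exp)\subset\ft$.

\subsection{The developing map and the linear variation}\label{sec:dev}

Call a point \emph{regular} if its isotropy Lie algebra is abelian. In the local model this means that $\xi$ lies in the interior of the chamber. The other points form a locally finite union of submanifolds of codimension at least three. Hence the set $\Mreg$ of regular points of the universal cover $\widetilde M$ is connected and simply connected.

For $x$ regular, $T_x=\G_x^0$ is a torus of some fixed dimension $q$. The manifold $Y_x=\s^{-1}(x)/T_x$ is a finite cover of the leaf through $x$, so it is a closed symplectic manifold $(Y_x,\omega_x)$, say of dimension $2n$. These manifolds form a fibre bundle over $\Mreg$. Parallel transport identifies their homology and cohomology with those of a fixed manifold $Y$, and the lattices of the tori $T_x$ with $\Lambda=(\Z^q)^*$. The Chern classes of $\s^{-1}(x)\to Y_x$ become one class $c\in H^2(Y,\Lambda)$.

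The symplectic form of $\G$ identifies the Lie algebra of $T_x$ with the conormal space of the leaf. The standard basis of $\Lambda$ thus gives an $\R^q$-valued 1-form on $\Mreg$. With the right choice of overall sign it equals $d\xi$ in every local model. So it is the differential of a map $\mu:\Mreg\to\R^q$.

By a \emph{chart} we mean a local model together with a lift to $\widetilde M$ of the natural map $\widetilde P\times V_+\to U$, where $\widetilde P$ is the universal cover of $P$. Its image is a component of the preimage of $U$. A chart identifies the homology of $Y$ with that of $P/T$, and in a chart we have
\[ \mu=\ell(\xi) \]
for an affine isomorphism $\ell:\ft^*\to\R^q$ whose linear part takes the weight lattice to $\Z^q$. It follows that $\mu$ extends continuously to $\widetilde M$. It is equivariant for a \emph{holonomy} homomorphism from $\pi_1(M)$ to $\Aff=\GL(q,\Z)\ltimes\R^q$. By \eqref{eq:locvar} there is a class $w\in H^2(Y,\R)$ with
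\begin{equation}\label{eq:var}
[\omega_x]=w+\langle\mu(x),c\rangle\qquad\text{for all }x\in\Mreg.
\end{equation}
For $A\in H_2(Y,\Z)$ we write
\[ f_A(\xi)=w(A)+\langle\xi,c(A)\rangle. \]
This is an \emph{integral affine function} on $\R^q$, meaning that its linear part lies in $\Lambda$. Its value at $\mu(x)$ is the $\omega_x$-area of $A$.

\subsection{The Weyl orbifold}

A \emph{label} is a pair $(a,\alpha)$, where $a$ is an integral affine function on $\R^q$, $\alpha\in\Z^q$ and $da(\alpha)=2$. Its \emph{reflection} is $\xi\mapsto\xi-a(\xi)\alpha$. A finite, possibly empty, set of labels $(a_i,\alpha_i)$ is a \emph{base} if $(da_i(\alpha_j))$ is a Cartan matrix of finite type. In that case the $da_i$ are linearly independent. After a translation, the base consists of the simple coroots and roots of a compact connected Lie group with weight lattice $\Z^q$, which is unique up to isomorphism. The Weyl chamber of this group is $\{a_i\geq0\text{ for all }i\}$.

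\begin{defi}\label{def:weyl}
A \emph{Weyl orbifold} $B=C/\Gamma$ consists of the following data.
\begin{enumerate}[(i)]
\item A connected, second countable Hausdorff space $C$ and a map $\delta:C\to\R^q$.
\item For each $b\in C$, a base $\Delta_b$ whose coroots vanish at $\delta(b)$. We require that $\delta$ maps some neighbourhood of $b$ homeomorphically onto an open subset of the chamber of $\Delta_b$, and that for $b'$ in this neighbourhood
\[ \Delta_{b'}=\{(a,\alpha)\in\Delta_b\mid a(\delta(b'))=0\}. \]
\item A subgroup $\Gamma\subset\Aff$, with the discrete topology, acting properly on $C$ so that $\delta$ and $b\mapsto\Delta_b$ are equivariant.
\end{enumerate}
An isomorphism is a homeomorphism of the spaces $C$ together with an element of $\Aff$, intertwining these data.
\end{defi}

A Weyl orbifold without labels is an effective integral affine orbifold, presented by its holonomy cover.

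The leaf space of $\G$ is a Weyl orbifold as follows. Let $\Gamma$ be the image of the holonomy. Let $M^h\to M$ be the corresponding regular $\Gamma$-covering, and let $C$ be the leaf space of $M^h$. The map $\mu$ induces $\delta:C\to\R^q$. Over a local model $U$ the holonomy factors through the linear action of $\pi_0(K)$ on $\fk^*/K^0=\ft^*_+$. Hence the part of $C$ over $U$ is a disjoint union of copies of $V_+$, permuted transitively by $\Gamma$ with finite stabilisers. Since the leaf space of $M$ is Hausdorff, $C$ is Hausdorff and the action is proper. The \emph{labels of a chart} are the simple coroots and roots of $K^0$, transported to $\R^q$ by $\ell$. They form the base $\Delta_b$ at the centre $b$ of the chart.

\begin{rmk}
The labels record the root data of the isotropy groups and do not depend on the charts. This can also be checked as follows. Proposition \ref{prop:key} below, which is proved for arbitrary charts, shows that the coroot $a$ is determined by its zero set. The root is then determined as well: for an affine function $f$, the function $f\circ\mu$ is smooth over a generic point of the facet exactly when $df(\alpha)=0$. Regarding the facets as mirrors turns $B$ into the orbifold of \cite{CFM3}.
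\end{rmk}

\section{Background on holomorphic spheres and the root system of a Poisson manifold}\label{sec:gw}

\subsection{The Gromov--Witten invariants}

Let $(Y,\omega)$ be a closed symplectic manifold and $0\neq A\in H_2(Y,\Z)$. For an $\omega$-tame almost complex structure $J$, let $\overline\M(A,J)$ be the space of genus zero stable maps in class $A$ with two marked points. The corresponding Gromov--Witten invariant is a bilinear form $\GW_A$ on $H^*(Y,\R)$. We only use the following standard properties (see \cite{FO,LT,HS}, and \cite{McD} for the setting of fibrations).
\begin{enumerate}[(GW1)]
\item $\GW_A$ is constant along any path of symplectic forms, whether or not they are cohomologous.
\item $\GW_A=0$ if $\overline\M(A,J)$ is empty for some tame $J$.
\item Suppose that, for some tame $J$, all elements of $\overline\M(A,J)$ are unobstructed and have no automorphisms. Then $\GW_A(u,v)$ is the integral of $\ev_1^*u\cup\ev_2^*v$ over $\overline\M(A,J)$.
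\end{enumerate}
By Poincar\'e duality there is an operator $\partial_A$ on $H^*(Y,\R)$ with
\[ \int_Y\partial_A(u)\cup v=\GW_A(u,v). \]

Now let $Y$ be as in Section \ref{sec:dev}. Since $\Mreg$ is connected, the orientation, the first Chern class $c_1\in H^2(Y,\R)$ and the operators $\partial_A$ of $(Y_x,\omega_x)$ do not depend on $x\in\Mreg$.

\subsection{The collapsing spheres}

\begin{lem}\label{lem:spheres}
For every label $(a,\alpha)$ of a chart there is a class $A\in H_2(Y,\Z)$ such that:
\begin{enumerate}[\rm(i)]
\item $f_A=a$, $c_1(A)=2$ and $\GW_A\neq0$;
\item $\langle\alpha,c\rangle=c_1-\frac14\partial_A(c_1^2)$ in $H^2(Y,\R)$;
\item if $\GW_{A'}\neq0$ and $f_{A'}$ vanishes on the hyperplane $\{a=0\}$, then $A'$ is a multiple of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in the chart and suppress $\ell$. Choose $\xi_0\in V_+$ at which $a$ is the only simple coroot that vanishes. The group $K'=K^0_{\xi_0}$ is connected and has roots $\pm\alpha$. Hence
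\[ \rho:Y=P/T\to S'=P/K' \]
is a bundle of 2-spheres with structure group $\mathrm{SO}(3)$. Its base is a finite cover of a leaf, and $\omega_{\xi_0}=\rho^*\omega'$ for a symplectic form $\omega'$ on $S'$.

Take $\eta$ in the interior of the chamber. For small $\tau>0$ we have
\[ \omega_{\xi_0+\tau\eta}=\rho^*\omega'+\tau\,d\langle\eta,\theta'\rangle , \]
where $\theta'$ is the $\fk'$-component of $\theta$, a connection on $P\to S'$. This form restricts to an area form on each fibre of $\rho$, and the horizontal spaces of $\theta'$ are orthogonal to the fibres.

Orient the fibres by this form. Let $A$ be their homology class and $e$ the Euler class of the vertical tangent bundle. Then $c_1(A)=e(A)=2$. The Chern number $c(A)$ of $K'\to K'/T$ is plus or minus the coroot, and the sign is plus because $A$ has positive area. Since $\rho^*\omega'(A)=0$, it follows that $f_A=a$. The vertical tangent bundle is associated to the character $\pm\alpha$ of $T$. So $e=\pm\langle\alpha,c\rangle$, and evaluating on $A$ gives $e=\langle\alpha,c\rangle$.

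Choose an $\omega'$-tame almost complex structure on $S'$. Let $J$ be the sum of its horizontal lift and a positively oriented complex structure on the fibres. For small $\tau$, the form $\omega_{\xi_0+\tau\eta}$ tames $J$, and $\rho$ is holomorphic. Suppose that $f_{A'}(\xi_0)=0$. A $J$-holomorphic stable map in class $A'$ projects to a holomorphic map to $S'$ of area $f_{A'}(\xi_0)=0$. The projection is therefore constant, and the map lies in a fibre. By (GW2), this proves (iii).

Taking $A'=A$, we see that the stable maps in class $A$ are the maps of degree one to the fibres. So $\overline\M(A,J)=Y\times_{S'}Y$, and there are no automorphisms. Along such a map, the linearised Cauchy--Riemann operator preserves the vertical tangent bundle. This is $\mathcal O(2)$ on the nonconstant component and is trivial on a constant one. On the quotient, which is a trivial bundle, the operator is the standard $\bar\partial$. Both operators are onto in genus zero, so the map is unobstructed. By (GW3),
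\[ \GW_A(u,v)=\int_{S'}\rho_*u\cup\rho_*v ,\qquad\text{that is,}\qquad \partial_A=\rho^*\rho_* , \]
where $\rho_*$ is integration over the fibre. In particular $\GW_A\neq0$, which completes (i).

Finally, $c_1-e$ vanishes on $A$, so $c_1=e+\rho^*z$ for some $z\in H^2(S',\R)$. The class $e^2$ is the pullback of the first Pontryagin class of the $\mathrm{SO}(3)$-bundle. Hence
\[ \partial_A(c_1^2)=\rho^*\rho_*(2e\cup\rho^*z)=4\rho^*z=4(c_1-e), \]
which is (ii).
\end{proof}

The next result compares facets that may lie far apart in $C$.

\begin{prop}\label{prop:key}
Let $(a,\alpha)$ and $(a',\alpha')$ be labels of two charts, and suppose that $a$ and $a'$ have the same zero set. Then $a=a'$ and $\langle\alpha,c\rangle=\langle\alpha',c\rangle$.
\end{prop}

\begin{proof}
Let $A$ and $A'$ be the classes given by Lemma \ref{lem:spheres}. By (i) and (iii), $A'$ is a multiple of $A$. Since $c_1(A')=2=c_1(A)$, we get $A'=A$. Now apply (i) and (ii).
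\end{proof}

\subsection{The volume polynomial}

Following \cite{CFM3}, consider the polynomial
\[ \vol(\xi)=\int_Y\big(w+\langle\xi,c\rangle\big)^n \]
on $\R^q$. By \eqref{eq:var} it is positive on $\mu(\Mreg)$.

\begin{lem}\label{lem:vol}
In any chart, $\vol\circ\ell$ changes sign under each simple reflection of $K^0$. It is the product of the positive coroots of $K^0$ and a polynomial that does not vanish at the origin.
\end{lem}

\begin{proof}
By \eqref{eq:locvar}, $\vol(\ell(\xi))=\int_{P/T}([\omega_S]+\langle\xi,c\rangle)^n$. A simple reflection $s$ acts on $P/T$, covering the identity of $P/K^0$. It reverses the orientation of the fibres $K^0/T$ and takes $\langle\xi,c\rangle$ to $\langle s\xi,c\rangle$. This gives the first claim. It follows that $\vol\circ\ell$ is divisible by the product of the $k$ positive coroots. Its homogeneous part of degree $k$ is
\[ \binom nk\int_{P/K^0}\omega_S^{n-k}\cdot\int_{K^0/T}\langle\xi,c\rangle^k. \]
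For regular $\xi$ the last factor is, up to a nonzero constant, the symplectic volume of a coadjoint orbit. So this part is nonzero, and the second claim follows.
\end{proof}

\subsection{The necessity of the conditions}

\begin{thm}\label{thm:nec}
The Weyl orbifold of $\G$ satisfies {\rm(L)}. If the source fibres of $\G$ are simply connected, it also satisfies {\rm(G)} and {\rm(P)}.
\end{thm}

\begin{proof}
By Lemma \ref{lem:vol}, every coroot that occurs in a label divides $\vol$. By Proposition \ref{prop:key}, distinct coroots have distinct zero sets. So there are only finitely many of them, say $a_1,\dots,a_r$.

Let $A_i$ be the class given by Lemma \ref{lem:spheres} for $a_i$. For a label $(a_j,\alpha)$, the integer
\[ n_{ij}:=da_i(\alpha)=\langle\alpha,c\rangle(A_i) \]
depends only on $i$ and $j$, again by Proposition \ref{prop:key}. For each $j$ choose a label $(a_j,\alpha_j)$ and let $s_j$ be its reflection, so that
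\[ a_i\circ s_j=a_i-n_{ij}a_j. \]

Let $R$ be the set of functions obtained from the $a_i$ by composing with products of the $s_j$. Since $\vol\circ s_j=-\vol$, every element of $R$ divides $\vol$. This has two consequences. First, each element of $R$ has constant sign on the connected set $\mu(\Mreg)$, and the $a_i$ are positive there. Second, $R$ is finite. Indeed, its elements have finitely many zero sets. Moreover, two functions in the orbit of one $a_i$ with the same zero set agree up to sign, because their linear parts have the same divisibility in $\Lambda$.

\smallskip
\textbf{The matrix $(n_{ij})$ is a generalised Cartan matrix.} We have $n_{ii}=2$. For each $i$ choose a point $\xi_i\in\mu(\widetilde M)$ at which $a_i$ vanishes and all other $a_j$ are positive. A generic point in the image of a facet with coroot $a_i$ will do. As $\xi_i$ and $\xi_j$ lie in the closure of $\mu(\Mreg)$, no element of $R$ takes opposite signs at these two points.

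Let $i\neq j$. The function $a_i-n_{ij}a_j\in R$ is positive at $\xi_j$, so evaluating it at $\xi_i$ gives $n_{ij}\leq0$. Suppose that $n_{ij}=0$. Then $R$ contains
\[ a_j\circ s_i\circ s_j=-a_j-n_{ji}a_i. \]
This function is negative at $\xi_i$, so evaluating it at $\xi_j$ gives $n_{ji}\geq0$. Hence $n_{ji}=0$.

\smallskip
\textbf{It is of finite type.} Consider the real coroots of the Kac--Moody algebra of $(n_{ij})$. Each is an integral combination of the simple ones, with coefficients $m_1,\dots,m_r$ that all have the same sign \cite[\S1.3, \S3.7]{Kac}. The corresponding function $\sum m_ia_i$ lies in $R$. Evaluate it at a fixed point of $\mu(\Mreg)$. All $a_i$ are positive there and $R$ is finite, so the $m_i$ are bounded. There are therefore finitely many real coroots. Hence the Weyl group of $(n_{ij})$ is finite and the matrix is of finite type \cite[Proposition 4.9]{Kac}. In particular the $da_i$ are linearly independent.

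\smallskip
\textbf{The map $\delta$ is a local homeomorphism to the chamber.} We know that $\delta(C)\subset\{a_1\geq0,\dots,a_r\geq0\}$. Suppose that $a_i(\delta(b))=0$, and take a chart centred over $b$. Since $a_i$ divides $\vol$, Lemma \ref{lem:vol} shows that $a_i$ is proportional to a positive coroot of the isotropy group. So it is a linear combination of the coroots in $\Delta_b$. By linear independence it is one of them. Near $\delta(b)$, the chamber of $\Delta_b$ therefore coincides with $\{a_1\geq0,\dots,a_r\geq0\}$. This proves (L).

\smallskip
\textbf{The strong case.} Now assume that the source fibres are simply connected. The homotopy sequence of $\s^{-1}(x)\to Y_x$ shows that $c:H_2(Y,\Z)\to\Lambda$ is onto. So $\alpha\mapsto\langle\alpha,c\rangle$ is injective, and Proposition \ref{prop:key} gives (G).

Deck transformations of $\widetilde M$ act on $H_2(Y,\Z)$ and preserve areas. Hence, for $\gamma\in\Gamma$ and $A\in H_2(Y,\Z)$, the function $f_A\circ\gamma$ equals $f_{A'}$ for some $A'$. Choose $A$ such that $c(A)$ is the $i$-th coordinate function. Then the $i$-th coordinate of $\gamma(0)$ is
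\[ f_A(\gamma(0))-f_A(0)=w(A')-w(A). \]
This lies in the finitely generated group $w(H_2(Y,\Z))$, which proves (P).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:levi}]
Choose one label for each $a_j$. These labels form a base, and we let $G$ be the corresponding group. The identity component of an isotropy group over $b\in C$ has the base $\Delta_b$. The stabiliser $G_{\delta(b)}$ has the same rank and the same Cartan matrix. If (G) holds, it has the same base.
\end{proof}

\section{The examples}\label{sec:ex}

Let $B=C/\Gamma$ be a Weyl orbifold satisfying (L). We may assume that $q\geq1$. After a translation, the $a_i$ are linear. We put $\fz^*=\bigcap_i\ker a_i$. The group $\Gamma$ permutes the $a_i$ and preserves the Cartan matrix. In particular, $\gamma(0)\in\fz^*$ for all $\gamma\in\Gamma$.

We will construct groupoids with leaf space $C$ and then divide by $\Gamma$. The following lemma takes care of the fact that $\Gamma$ need not act freely.

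\begin{lem}\label{lem:quot}
Let $\G'\rightrightarrows M'$ be a source proper symplectic groupoid on which $\Gamma$ acts by automorphisms. Suppose that its leaf space is equivariantly identified with $C$, with developing map $\delta$ and with the labels of $C$. Then $B$ is the leaf space of a source proper symplectic groupoid. The latter has simply connected source fibres if $\G'$ does.
\end{lem}

\begin{proof}
By a theorem of Serre \cite[Proposition 15]{Se}, the finite group $\GL(q,\Z/3)$ acts freely and algebraically on some smooth complete intersection surface $F$. This surface is simply connected and has an invariant K\"ahler form. Let $\Gamma$ act on $F$ through its linear part modulo $3$.

The diagonal action on $M'\times F$ is proper, because the action on $C$ is. The stabiliser of a point of $C$ is finite, so it injects into $\GL(q,\Z)$, and by Minkowski's lemma into $\GL(q,\Z/3)$. Hence the diagonal action is also free. Multiply $\G'$ by the pair groupoid of $F$ and divide by $\Gamma$. The result is a source proper symplectic groupoid whose source fibres are those of $\G'$ multiplied by $F$. The holonomy cover of its base is $M'\times F$, so its Weyl orbifold is $B$.
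\end{proof}

\subsection{The examples of source proper type}\label{sec:weak}

Let $\h$ be the compact semisimple Lie algebra with Cartan matrix $(n_{ij})$. Identify its Weyl chamber with $\R^r_{\geq0}$ by means of the simple coroots. Let $\chi:\h^*\to\R^r_{\geq0}$ send each coadjoint orbit to its point in the chamber. Write $\mathbf a=(a_1,\dots,a_r)$ and set
\[ N=\{(\zeta,b)\in\h^*\times C\mid \chi(\zeta)=\mathbf a(\delta(b))\}. \]
Fix a pinning of $\h$. Then $\Gamma$ acts on $\h$ by diagram automorphisms, and hence on $N$.

By a \emph{selection} we mean a choice of one label $(a_j,\alpha_j)$ for each $j$. A selection is a base, so it determines a compact connected group $G$ with $\g^*=\h^*\times\fz^*$. It also determines the projection $z:\R^q\to\fz^*$ along the span of the $\alpha_j$. Every point of $C$ has an open neighbourhood on which $\delta$ is injective and all labels belong to one selection. The map
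\[ (\zeta,b)\mapsto\big(\zeta,z(\delta(b))\big) \]
identifies the part $N'$ of $N$ over such a neighbourhood with an invariant open subset of $\g^*$.

These maps form a Poisson atlas. Indeed, for two selections we have $z'-z=\lambda\circ\mathbf a$ with $\lambda:\R^r\to\fz^*$ linear. So the transition map is $(\zeta,z)\mapsto(\zeta,z+\lambda(\chi(\zeta)))$. At a point $(\zeta,b)$ of the overlap, both selections contain $\Delta_b$. Thus $\lambda$ vanishes on the roots of the stabiliser $\h_\zeta$. On a slice through $\zeta$, the invariant function $\lambda\circ\chi$ is then the restriction of a linear function on $\h_\zeta^*$. So it is a smooth Casimir near $\zeta$, and the transition map is Poisson.

Over $N'$, the Weinstein groupoid of $N$ is the action groupoid $\widetilde G\ltimes N'$ of the universal cover of $G$. It maps onto the source proper symplectic groupoid $G\ltimes N'\subset T^*G$, with kernel $\pi_1(G)\times N'$. This kernel is the closure of its part over the regular points. Over those points it consists of the exponentials of the covectors $d(f\circ\delta)$, for $f\in\Lambda$. So it does not depend on the selection, and it is preserved by $\Gamma$.

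The quotients $G\ltimes N'$ therefore glue to a source proper symplectic groupoid over $N$, with an action of $\Gamma$. Its leaf space is $C$, with the given developing map and labels. Lemma \ref{lem:quot} and Theorem \ref{thm:nec} now prove part (a) of the Main Theorem.

\subsection{The Kummer family}

From now on we also assume (G) and (P). There is then only one selection, and so only one group $G$. Its maximal torus is $T=\Lambda_\R/\Lambda$, and $\ft^*=\R^q$. To make the source fibres simply connected, we need leaves whose spheres account for all of $\pi_1(G)$.

By (P), the coordinates of the vectors $\gamma(0)$ generate a finitely generated subgroup $\Pi\subset\R$. Let $\cP$ be the group of integral affine functions $f$ with $f(0)\in\Pi$. It is a free abelian group of finite rank, and $\Gamma$ acts on it by $f\mapsto f\circ\gamma^{-1}$. Taking linear parts gives an equivariant surjection $\lambda:\cP\to\Lambda$. Evaluation at $\xi\in\R^q$ extends linearly to $\cP_\R=\cP\otimes\R$, and
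\begin{equation}\label{eq:ev}
\ev_\xi=\ev_0+\langle\xi,\lambda(\cdot)\rangle,\qquad \ev_{\gamma\xi}\circ\gamma=\ev_\xi .
\end{equation}

Put $L=\cP\oplus\Z$, with $\Gamma$ acting trivially on $\Z$. Its rank $m$ is at least $2$. For $\varepsilon>0$, let $\M_\varepsilon$ be the open set of inner products $g$ on $L_\R$ for which all nonzero vectors of $\frac12L$, and all nonzero vectors of $\frac12L^*$ in the dual inner product, are longer than $8\varepsilon$.

\begin{prop}\label{prop:kummer}
There are a fibre bundle $Z\to\M_\varepsilon$ with closed simply connected fibres $Z_g$, a smooth family of symplectic forms $\sigma_g$ on the fibres, a closed 2-form $\beta$ on $Z$, and a principal $T$-bundle $E\to Z$ with connection $\theta$, with the following properties. Write $\beta_\xi=\beta+\langle\xi,d\theta\rangle$.
\begin{enumerate}[\rm(i)]
\item The form $\sigma_g+\beta_\xi$ is symplectic on $Z_g$ for every $\xi\in\R^q$.
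\item The cohomology class of $\sigma_g$ is locally constant in $g$.
\item The Chern class of $E$ maps $H_2(Z_g,\Z)$ onto $\Lambda$.
\item The group $\Gamma$ acts on $E\to Z\to\M_\varepsilon$, compatibly with its linear action on $T$. The family $\sigma$ is invariant, $\theta$ is equivariant, and $\gamma^*\beta_{\gamma\xi}=\beta_\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{The fibres.} Let $\T=L_\R/L$, and give $X=\T\times(L_\R^*/L^*)$ the canonical symplectic form $\omega_{\mathrm{can}}$ of a quotient of $T^*\T$. The involution $-1$ of $X$ has $2^{2m}$ fixed points. For $g\in\M_\varepsilon$, the balls of radius $\varepsilon$ around these points, for the metric $g\oplus g^*$, are disjoint standard symplectic balls. Remove their interiors, divide by $\pm1$ and collapse the Hopf circles on the boundary. This symplectic cut \cite{Le} gives a closed symplectic manifold $(Z_g,\sigma_g)$, containing $2^{2m}$ exceptional divisors $\CP^{m-1}$. The construction involves no choices. It therefore gives a smooth bundle $Z\to\M_\varepsilon$, on which $\GL(L)$ acts preserving $\sigma$.

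Let $\bar Z_g$ be obtained from $Z_g$ by collapsing each divisor to a point. It is homeomorphic to $X/\pm1$. This space is simply connected, because $\Z^{2m}\rtimes\{\pm1\}$ is generated by elements with fixed points \cite{Ar} (see also \cite{Sp}). The divisors are simply connected, so $Z_g$ is simply connected too, and $H_2(Z_g,\Z)\to H_2(\bar Z_g,\Z)$ is onto.

The group $H_2(Z_g,\R)$ is spanned by lines in the divisors and by cycles coming from the complement of the balls in $X$. The areas of the former depend only on $\varepsilon$, and on the latter $\sigma_g$ is $\omega_{\mathrm{can}}$. This proves (ii).

\smallskip
\textbf{A torus bundle over $\T$.} Use coordinates $(y,u)\in\cP_\R/\cP\times\R/\Z$ on $\T$. Write $T$ additively, and let $E_0\to\T$ be the quotient of $\cP_\R/\cP\times\R\times T$ by
\[ (y,u,t)\sim(y,u+1,t+2\lambda(y)). \]
It has the connection $\theta_0=dt-2u\,\lambda(dy)$, with curvature $d\theta_0=2\lambda(dy)\wedge du$. The involution lifts to $E_0$ as $(y,u,t)\mapsto(-y,-u,t)$, and the lift preserves $\theta_0$. It acts trivially on the fibres over the fixed points, since $2\lambda(y)=0$ there. The group $\Gamma$ acts by $(y,u,t)\mapsto(\gamma y,u,\gamma t)$. This action commutes with the involution, and $\theta_0$ is equivariant.

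Put $\beta^0=2\,\ev_0(dy)\wedge du$. By \eqref{eq:ev}, the forms
\[ \beta^0_\xi:=\beta^0+\langle\xi,d\theta_0\rangle=2\,\ev_\xi(dy)\wedge du \]
satisfy $\gamma^*\beta^0_{\gamma\xi}=\beta^0_\xi$.

\smallskip
\textbf{Transfer to $Z$.} Fix a smooth function $\psi:[0,\infty)\to[0,1]$ that equals $0$ on $[0,2\varepsilon]$ and $1$ on $[3\varepsilon,\infty)$. Define $\phi_g:\T\to\T$ by
\[ \phi_g(x_0+v)=x_0+\psi(|v|_g)\,v\qquad\text{for }x_0\in\tfrac12L/L\text{ and }|v|_g\leq4\varepsilon, \]
and as the identity elsewhere. It commutes with $-1$ and is homotopic to the identity.

Pull back $E_0$, $\theta_0$ and $\beta^0$ along the equivariant map
\[ \M_\varepsilon\times X\to\T,\qquad (g,x,p)\mapsto\phi_g(x). \]
This map is locally constant near the balls. So near the balls the pullback of $\beta^0$ vanishes, the bundle with its connection is a product, and the involution acts trivially on the $T$-factor. The pullbacks therefore descend modulo $\pm1$ and extend over the divisors. This defines $E$, $\theta$ and $\beta$, and (iv) holds by construction.

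Near the divisors, $\sigma_g+\beta_\xi=\sigma_g$. Elsewhere this form is $\omega_{\mathrm{can}}$ plus a 2-form pulled back from the base $\T$. Such a form is always nondegenerate, which proves (i).

Finally, $E|_{Z_g}$ is pulled back from a topological $T$-bundle over $\bar Z_g$. For primitive $f\in\cP$, consider the 2-torus $\T_f=(\R f/\Z f)\times(\R/\Z)$ in $\T\times\{0\}\subset X$. The quotient $\T_f/\pm1$ is a 2-sphere that maps to $\bar Z_g$. The Chern number on this sphere is
\[ \frac12\int_{\T_f}\phi_g^*d\theta_0=\frac12\int_{\T_f}d\theta_0=\lambda(f). \]
Since $\lambda$ and $H_2(Z_g,\Z)\to H_2(\bar Z_g,\Z)$ are onto, this proves (iii).
\end{proof}

\subsection{The examples of strong source proper type}

The manifold $N$ of Section \ref{sec:weak} now has an action of $G$ and an equivariant local diffeomorphism $N\to\g^*$. From here on we denote this map by $\zeta$. The linear parts of the elements of $\Gamma$ are automorphisms of the based root datum of $G$. Using the pinning, we lift them to automorphisms of $G$ that preserve $T$. Then $G\rtimes\Gamma$ acts properly on $N$, and $\Gamma$ acts on $\g^*$ by affine maps with translational parts in $\fz^*=(\g^*)^G$.

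Since $B$ need not be compact, some care is needed to find one $\varepsilon$ that works everywhere.

\begin{lem}
For small $\varepsilon$ there is a smooth map $g:N\to\M_\varepsilon$ that is $G$-invariant and $\Gamma$-equivariant.
\end{lem}

\begin{proof}
The inner products on $L_\R$ form a convex cone, and $\Gamma$ acts properly on $C$. So a partition of unity gives a continuous equivariant map from $C$ to this cone. The cone has a $\GL(L)$-equivariant retraction onto the well-rounded forms of minimum one, and these form a compact set modulo $\GL(L)$ \cite{Ash}. Composing, we get an equivariant map $g_0$ on $C$ for which the lengths of nonzero vectors of $L$ and $L^*$ are bounded below uniformly.

Each $b\in C$ has a neighbourhood that is invariant under its stabiliser, is disjoint from its other translates, and on which $\frac12g_0\leq g_0(b)\leq2g_0$. Extend the constant map $g_0(b)$ equivariantly to the union of the translates. Patch these locally constant maps with a smooth $(G\rtimes\Gamma)$-invariant partition of unity on $N$. The result $g$ satisfies $\frac12g_0\leq g\leq 2g_0$, so it takes values in some $\M_\varepsilon$.
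\end{proof}

Let $\widehat E=E\times_TG\to Z$, with the induced connection $\hat\theta$. Put
\[ Q=\widehat E\times_{\M_\varepsilon}N,\qquad M'=Q/G, \]
where the fibre product is taken along $g$ and $G$ acts diagonally. The action is free, and $Q\to N$ is a fibre bundle whose fibres $\widehat E|_{Z_g}$ are compact.

These fibres are simply connected. Indeed, $Z_g$ is simply connected, and the boundary map $\pi_2(Z_g)\to\pi_1(T)\to\pi_1(G)$ is onto by Proposition \ref{prop:kummer}(iii).

Let $N'\subset N$ be a $G$-invariant open set that embeds in $\g^*$ and is mapped by $g$ into a ball in $\M_\varepsilon$. By Proposition \ref{prop:kummer}(ii), the forms $\sigma_g$ extend to a closed 2-form $\tilde\sigma$ on the part of $Z$ over this ball. On $Q|_{N'}$ consider the closed $G$-invariant form
\[ \Omega=\tilde\sigma+\beta+d\langle\zeta,\hat\theta\rangle . \]
Up to sign, $\zeta$ is a moment map for it.

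We claim that $\Omega$ is symplectic. On a level set of $\zeta$ it restricts to
\begin{equation}\label{eq:level}
\sigma_g+\beta+\langle\zeta,d\hat\theta\rangle .
\end{equation}
For this form the horizontal and vertical spaces of $\hat\theta$ are orthogonal. On the vertical space it is $-\langle\zeta,[\cdot,\cdot]\rangle$, with kernel $\g_\zeta$. On a horizontal space it is $\sigma_g+\beta_\xi$, where $\xi$ is the restriction to $\ft$ of a conjugate of $\zeta$. This is nondegenerate by Proposition \ref{prop:kummer}(i). So the kernel of \eqref{eq:level} is generated by $\g_\zeta$.

Now let $v\in\ker\Omega$. By the moment map condition, $v$ is tangent to a level set. Hence it is generated by some $\eta\in\g_\zeta$, and $d\langle\zeta,\eta\rangle=0$ at the given point. Since $\zeta$ is a submersion, $\eta=0$. This proves the claim.

Thus $Q|_{N'}/G$ is a Poisson manifold. Its symplectic leaves are the reductions of the forms \eqref{eq:level}, which do not involve the choice of $\tilde\sigma$. These Poisson structures therefore glue to one on $M'$, with leaf space $N/G=C$.

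The gauge groupoid of $Q|_{N'}$ has simply connected source fibres. So it is the restriction of the Weinstein groupoid of $M'$ to the saturated open set $Q|_{N'}/G$. It follows that the Weinstein groupoid is Hausdorff and source proper. Locally it is Morita equivalent to $G\ltimes N'$, by means of $Q|_{N'}$. Its developing map is therefore $\delta$, and its labels are those of $C$.

The group $\Gamma$ acts on $Q$ and on $M'$. Since $\gamma(0)$ is $G$-invariant, we have $\langle\gamma(0),d\hat\theta\rangle=\langle\gamma(0),d\theta\rangle$. Proposition \ref{prop:kummer}(iv) then gives
\[ \gamma^*\big(\beta+\langle\gamma\zeta,d\hat\theta\rangle\big)=\gamma^*\beta_{\gamma(0)}+\langle\zeta,d\hat\theta\rangle=\beta+\langle\zeta,d\hat\theta\rangle . \]
So $\Gamma$ preserves the forms \eqref{eq:level}. It acts on $M'$ by Poisson diffeomorphisms, and hence on the Weinstein groupoid. Lemma \ref{lem:quot} now produces a Poisson manifold of strong source proper type with leaf space $B$. Together with Theorem \ref{thm:nec}, this proves part (b) of the Main Theorem. \qed

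\begin{rmk}
The difference between (a) and (b) is already visible for $q=2$. Let $\Gamma$ be trivial and let $C$ be the half-plane $\{x\geq0\}$ minus the origin, so that there are two facets. Label the first by $(x,(2,0))$, which is the base of $\mathrm{SU}(2)\times S^1$.
\begin{enumerate}[(i)]
\item Label the second by $(2x,(1,0))$, the base of $\mathrm{SO}(3)\times S^1$. Then (L) fails, and $C$ is not the leaf space of a source proper groupoid.
\item Label the second by $(x,(2,1))$, the base of $\mathrm{U}(2)$. Then $C$ is the leaf space of a source proper groupoid, but not of one with simply connected source fibres.
\end{enumerate}
In (ii) the two reflections generate an infinite group, although the polynomial $x$ changes sign under both. So (G) does not follow from the properties of the volume polynomial in Lemma \ref{lem:vol}.
\end{rmk}

\subsection{The Weyl groups}

The Weyl group of \cite{CFM3} is the kernel of the map from the orbifold fundamental group of $B$, with mirrors along the facets, to that of its regular part. Equivalently, it is the orbifold fundamental group of the universal cover $\widetilde C$ of $C$, with mirrors along the facets. Here a facet is the closure of a component of the stratum of codimension one.

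Since $\widetilde C$ is simply connected, this group is the Coxeter group with one generator for each facet of $\widetilde C$ (see \cite[Chapter 9]{Da}). If two facets meet, the product of their generators has the same order as the product of their reflections. Otherwise it has infinite order.

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
For a Poisson manifold of source proper type, let $(W_0,I_0)$ be the Weyl group of the Cartan matrix in (L). Let $\kappa$ send a facet with coroot $a_j$ to the $j$-th simple reflection. The description above shows that $\kappa$ has the required property.

Conversely, let $\kappa$ be given. We may assume that it is onto and that $I\subset\Z$. For $s\in I$, let $X_s\subset\R^3$ be the union of the lines $\R\times\{s\}\times\{0\}$ and $\{s\}\times\R\times\{1\}$ with the segments $\{t\}\times\{s\}\times[0,1]$, for all $t$ with $m(s,t)<\infty$. This includes $t=s$, so $X_s$ is connected. Let $U_s$ be the open $\frac13$-neighbourhood of $X_s$. Then $U_s$ meets $U_t$ if $m(s,t)<\infty$, and otherwise their closures are disjoint. In particular, distinct $s$ and $t$ with $\kappa(s)=\kappa(t)$ give disjoint sets.

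Let $H$ be a compact connected semisimple group with Weyl group $(W_0,I_0)$, with Weyl chamber $D$ and simple coroots $a_i$, $i\in I_0$. Put
\[ C=\Big\{(\xi,z)\in D\times\R^3\ \Big|\ z\in\bigcup_{\kappa(s)=i}U_s\ \text{ whenever } a_i(\xi)=0\Big\}. \]
This is an open subset of the Weyl chamber of $H\times(S^1)^3$. It contains the interior of the chamber, so it is contractible. With $\Gamma$ trivial, it is a Weyl orbifold satisfying (L), (G) and (P). Its facets are indexed by $I$, and the facets $s$ and $t$ meet exactly when $m(s,t)<\infty$. By the Main Theorem, it is the leaf space of a Poisson manifold of strong source proper type, and the Weyl group of this Poisson manifold is $(W,I)$.
\end{proof}

\begin{thebibliography}{OSWW17}

\bibitem[Arm68]{Ar}
M.~A. Armstrong.
\newblock The fundamental group of the orbit space of a discontinuous group.
\newblock {\em Proc. Cambridge Philos. Soc.}, 64:299--301, 1968.

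\bibitem[Ash84]{Ash}
A.~Ash.
\newblock Deformation retracts with lowest possible dimension of arithmetic quotients of self-adjoint homogeneous cones.
\newblock {\em Math. Ann.}, 268:69--76, 1984.

\bibitem[CF05]{CF}
M.~Crainic and R.~L. Fernandes.
\newblock Rigidity and flexibility in {P}oisson geometry.
\newblock {\em Trav. Math.}, 16:53--68, 2005.

\bibitem[CFM19a]{CFM1}
M.~Crainic, R.~L. Fernandes, and D.~Mart\'inez Torres.
\newblock Poisson manifolds of compact types ({PMCT} 1).
\newblock {\em J. Reine Angew. Math.}, 756:101--149, 2019.

\bibitem[CFM19b]{CFM2}
M.~Crainic, R.~L. Fernandes, and D.~Mart\'inez Torres.
\newblock Regular {P}oisson manifolds of compact types.
\newblock {\em Ast\'erisque}, 413, 2019.

\bibitem[CFM25]{CFM3}
M.~Crainic, R.~L. Fernandes, and D.~Mart\'inez Torres.
\newblock Poisson manifolds of compact types.
\newblock With an appendix by J.~Mundinger. arXiv:2504.06447, 2025.

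\bibitem[Dav08]{Da}
M.~W. Davis.
\newblock {\em The geometry and topology of {C}oxeter groups}.
\newblock Princeton University Press, 2008.

\bibitem[FO99]{FO}
K.~Fukaya and K.~Ono.
\newblock Arnold conjecture and {G}romov--{W}itten invariant.
\newblock {\em Topology}, 38:933--1048, 1999.

\bibitem[HS24]{HS}
A.~Hirschi and M.~Swaminathan.
\newblock Global {K}uranishi charts and a product formula in symplectic {G}romov--{W}itten theory.
\newblock {\em Selecta Math.}, 30, 2024.

\bibitem[Kac90]{Kac}
V.~G. Kac.
\newblock {\em Infinite dimensional {L}ie algebras}.
\newblock Cambridge University Press, third edition, 1990.

\bibitem[Kno24]{Kn}
F.~Knop.
\newblock Classification of multiplicity free quasi-{H}amiltonian manifolds.
\newblock {\em Pure Appl. Math. Q.}, 20, 2024.

\bibitem[Ler95]{Le}
E.~Lerman.
\newblock Symplectic cuts.
\newblock {\em Math. Res. Lett.}, 2:247--258, 1995.

\bibitem[LT98]{LT}
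J.~Li and G.~Tian.
\newblock Virtual moduli cycles and {G}romov--{W}itten invariants of general symplectic manifolds.
\newblock In {\em Topics in symplectic 4-manifolds}, pages 47--83. International Press, 1998.

\bibitem[Mar14]{Mar}
D.~Mart\'inez Torres.
\newblock A {P}oisson manifold of strong compact type.
\newblock {\em Indag. Math.}, 25:1154--1159, 2014.

\bibitem[McD00]{McD}
D.~McDuff.
\newblock Quantum homology of fibrations over {$S^2$}.
\newblock {\em Internat. J. Math.}, 11:665--721, 2000.

\bibitem[OSWW17]{OSWW}
G.~Occhetta, L.~E. Sol\'a Conde, K.~Watanabe, and J.~A. Wi\'sniewski.
\newblock Fano manifolds whose elementary contractions are smooth {$\mathbb P^1$}-fibrations: a geometric characterization of flag varieties.
\newblock {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 17:573--607, 2017.

\bibitem[Rua93]{Ru}
Y.~Ruan.
\newblock Symplectic topology and extremal rays.
\newblock {\em Geom. Funct. Anal.}, 3:395--430, 1993.

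\bibitem[Ser58]{Se}
J.-P. Serre.
\newblock Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique {$p$}.
\newblock In {\em Symposium internacional de topolog\'ia algebraica}, pages 24--53. Mexico City, 1958.

\bibitem[Spa56]{Sp}
E.~Spanier.
\newblock The homology of {K}ummer manifolds.
\newblock {\em Proc. Amer. Math. Soc.}, 7:155--160, 1956.

\bibitem[Zwa21]{Zw}
L.~Zwaan.
\newblock Poisson manifolds of strong compact type over 2-tori.
\newblock arXiv:2103.04157, 2021.

\end{thebibliography}

\end{document}
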